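\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\St{{\mathcal S}}
\def\D{{\mathcal D}}
\def\eps{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}
\numberwithin{equation}{section}

\begin{document}

\title{Topological rigidity of Lozi attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the topology of a Lozi strange attractor determines its dynamics up to iteration. The result holds for every small $b>0$ and almost every $a\ge 3/2$ in the Misiurewicz parameter set. Every homeomorphism between two such attractors is asymptotic, under backward iteration, to a conjugacy between iterates of the two maps. In consequence, homeomorphic attractors have commensurable entropies, and there are continuum many topological types of Lozi attractors. This is an analogue, for a planar family of non-uniformly hyperbolic attractors, of the Ingram conjecture for tent maps. We also show that none of these attractors is homeomorphic to an inverse limit of unimodal maps.
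\end{abstract}

\section{Introduction}\label{sec:intro}

The H\'enon maps \cite{H} and the Lozi maps \cite{L},
$$L_{a,b}:(x,y)\mapsto(1+y-a|x|,\,bx),$$
are the standard two-parameter families of plane homeomorphisms with strange attractors. In 1980, Misiurewicz \cite{M} proved that $L_{a,b}$ has a mixing attractor $\Lambda_{a,b}$ for an open set of parameters, extended in \cite{MS2} to
$\M=\{(a,b): b>0,\ a\sqrt2-b>2,\ 2a+b<4\}$. A basic question about such an attractor is how much of the dynamics can be recovered from it as a bare topological space.

In one dimension a great deal is known. Williams \cite{W} represented hyperbolic 1-dimensional attractors as inverse limits of branched manifolds. For the closely related substitution tiling spaces, Barge and Swanson \cite{BSw} proved that homeomorphic spaces carry conjugate powers of their inflation maps. For $b=0$ the Lozi family reduces to the tent family, and in 2012 Barge, Bruin and \v Stimac \cite{BBS} proved the Ingram conjecture: inverse limits of tent maps with different slopes are not homeomorphic. Their proof uses a ray that lies outside the attractor. For the attractor alone, rigidity is known under conditions on the critical orbit; see \cite{ABC}, \cite{BrS2}. Much of this work was motivated by the planar families. Bruin and \v Stimac \cite{BrS1} asked whether rigidity phenomena of this kind extend to H\'enon and Lozi attractors. They also suggested that H\'enon attractors may be homeomorphic to unimodal inverse limits only at the periodic parameters treated by Barge and Holte \cite{BH}.

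In two dimensions, Barge \cite{B} showed in 1987 that Williams' representation fails for some H\'enon maps. Boro\'nski and \v Stimac \cite{BS1}, building on Crovisier and Pujals \cite{CP}, found the right replacement: on their attractors, the Lozi maps in $\M$ and the H\'enon maps with Wang--Young parameters are conjugate to natural extensions of maps on densely branching trees, and no simpler tree will do. A classification of these maps up to conjugacy is given in \cite{BS2}; see also \cite{MS}. These results concern maps that respect the dynamics. We know of no classification of these attractors up to homeomorphism.

In this paper we give such a classification for typical Lozi attractors with small Jacobian. Let
$$\St=\{(a,b): a\ge 3/2,\ 0<b<b_0,\ 2a+b<4\}\subset\M,$$
where $b_0>0$ is a small universal constant. For $x\in\Lambda_{a,b}$ and $n\in\Z$, let $x_n$ be the first coordinate of $L_{a,b}^n(x)$. We call $(a,b)\in\St$ \emph{Diophantine} if there is $c_*>0$ such that
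\begin{equation}\label{e:dioph}
|z_n|\ge c_*e^{-n}\quad\text{for all } n\ge1 \text{ and all } z\in\Lambda_{a,b} \text{ with } z_0=0 .
\end{equation}
We denote the set of Diophantine parameters by $\D$.

\begin{theorem}\label{thm:rigid}
Let $f:\Lambda\to\Lambda$ and $g:\Lambda'\to\Lambda'$ be Lozi maps with parameters in $\D$, restricted to their attractors, and let $h:\Lambda\to\Lambda'$ be any homeomorphism. Then there are integers $p,q\ge1$ and a homeomorphism $H:\Lambda\to\Lambda'$ such that $H\circ f^p=g^q\circ H$ and
$$\lim_{k\to\infty}\ \sup_{x\in\Lambda}\ |g^{-k}(h(x))-g^{-k}(H(x))|=0 .$$
\end{theorem}

Thus $\Lambda$ and $\Lambda'$ are homeomorphic if and only if some iterates of $f$ and $g$ are conjugate. In that case the ratio of the topological entropies is rational. The homeomorphism $h$ is not assumed to extend to the plane or to have any regularity. The hypothesis on the parameters is typical.

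\begin{theorem}\label{thm:ae}
For every $b\in(0,b_0)$ and Lebesgue almost every $a$ with $(a,b)\in\St$, we have $(a,b)\in\D$.
\end{theorem}

The classification separates almost all pairs of parameters.

\begin{theorem}\label{thm:types}
Let $(a',b')\in\D$ and $b\in(0,b_0)$. There are at most countably many $a$ such that $(a,b)\in\D$ and $\Lambda_{a,b}$ is homeomorphic to $\Lambda_{a',b'}$. In particular, for each such $b$ the attractors $\Lambda_{a,b}$ have continuum many topological types.
\end{theorem}

Finally, the optimality theorem of \cite{BS1} has a purely topological counterpart. Call a continuous surjection between compact intervals \emph{unimodal} if it has at most two laps and is strictly monotone on each.

\begin{theorem}\label{thm:unimodal}
If $(a,b)\in\D$, then $\Lambda_{a,b}$ is not homeomorphic to the inverse limit of any sequence of unimodal maps.
\end{theorem}

The source of rigidity is a 2-dimensional effect. A tent map folds all parallel arcs at the same place. A Lozi map folds two parallel arcs at slightly different depths, and the dynamics magnifies the difference. Therefore two long arcs can follow each other only if their pasts are close (Proposition \ref{prop:couple}). The statement that two arcs follow each other is topological, so this lets a homeomorphism detect the past.

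Several ideas come from earlier work. Rescaling a homeomorphism and applying the pigeonhole principle follows the pattern of the rigidity theory of tiling spaces \cite{BSw}. Symmetric arcs and the arc-component of the fixed point are the main tools of \cite{BBS}, \cite{BrS2} and \cite{ABC}. Lemma \ref{lem:length} is an elementary version of the growth estimates in \cite{D}, and Lemma \ref{lem:lap} adapts a construction from \cite{BB}. The transversality and monotonicity arguments in Section \ref{sec:par} are of the kind used in \cite{BM} and \cite{IS}. We prove all of these facts in the form needed here.

The paper is organized as follows. In Section \ref{sec:pre} we study continua and straight segments in a Lozi attractor. In Section \ref{sec:couple} we prove the rigidity of arcs that follow each other. In Section \ref{sec:homeo} we prove Theorems \ref{thm:rigid} and \ref{thm:unimodal}. In Section \ref{sec:par} we prove Theorems \ref{thm:ae} and \ref{thm:types}, and list some questions.

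\section{Preliminaries on the Lozi maps}\label{sec:pre}

Throughout, $O(\cdot)$ denotes a universal bound, and $b_0$ is taken small enough for the finitely many inequalities that require it. The constants $C,c>0$ may depend on the parameters, and later on $h$.

Fix $(a,b)\in\St$. Write $\Lambda=\Lambda_{a,b}$, $f=L_{a,b}|_\Lambda$ and $\lambda=a-b>1.49$. We recall some facts from \cite{M}, \cite{MS2} and \cite{BS1}. Let $X$ be the fixed point in the first quadrant, and let $Z$ be the first intersection of its unstable manifold $W^u_X$ with the horizontal axis. The straight segment $J=[Z,f(Z)]$ contains $X$, its preimages lie in the right half-plane, and $W^u_X$ is the increasing union of the arcs $f^n(J)$. The triangle $\Delta$ with vertices $Z,f(Z),f^2(Z)$ is forward invariant, and $\Lambda=\bigcap_n L_{a,b}^n(\Delta)$. This continuum is the closure of $W^u_X$, it has a trapping neighborhood, and periodic points are dense in it.

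We identify a point $x=(x_0,bx_{-1})\in\Lambda$ with its sequence $(x_n)_{n\in\Z}$. Then $f$ is the shift, and
\begin{equation}\label{e:rec}
x_{n+1}=1-a|x_n|+bx_{n-1},\qquad 1-a-O(b)\le x_n\le 1+O(b).
\end{equation}
If $d=x-y$ is the difference of two orbits, then $\max(|d_n|,|d_{n-1}|)$ grows by a factor of at most $a+b<3$ per forward step, and at most $3/b$ per backward step.

\subsection{Continua and segments}

For a continuum $K\subset\Lambda$, its \emph{width at time $n$} is the length $w_n(K)$ of the interval $\{x_n:x\in K\}$. We say that $K$ \emph{folds at time $n$} if $x_n$ takes both positive and negative values on $K$.

\begin{lem}\label{lem:width}
Let $K\subset\Lambda$ be a continuum and $w_n=w_n(K)$.
\begin{enumerate}[(1)]
\item $\frac23w_n\le w_{n+1}\le3w_n$.
\item If $K$ folds at time $n$ and $w_n\le1/10$, then it does not fold at time $n+1$.
\item If $w_n\le1/30$, then $w_{n-t}\le2\cdot1.04^{-t}w_n$ for all $t\ge0$.
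\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{e:rec}, $w_{n+1}\le aw_n+bw_{n-1}$ and $\frac a2w_n\le w_{n+1}+bw_{n-1}$. In the second inequality $\frac a2$ can be replaced by $a$ if $K$ does not fold at time $n$. If $w_{n-1}>\frac32w_n$, then $bw_{n-2}>w_{n-1}/12$, so $w_{n-2}>2w_{n-1}$. By induction the widths would be unbounded. This proves (1). In (2) we have $x_{n+1}>0$ on $K$. If $w_n\le1/30$, then by (1) and (2) $K$ does not fold at both $n-2$ and $n-1$. So $w_n\ge(a-\frac32b)(\frac a2-\frac32b)w_{n-2}\ge1.1\,w_{n-2}$, and (3) follows.
\end{proof}

In particular, the diameter of $K$ is at most $2w_0(K)$. An arc is a finite union of small arcs, so its widths tend to zero exponentially in backward time.

\begin{lem}\label{lem:linear}
Let $n<m$, and suppose that $x$ and $y$ have the same signs at times $n+1,\dots,m-1$, where zero may be given either sign. There are numbers $A,B,\kappa$, depending only on these signs, such that $d=x-y$ satisfies
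$$d_m=Ad_{n+1}+Bd_n,\qquad |d_{m-1}-\kappa d_m|\le b^{m-n-1}|d_n|,$$
with $|A|\ge\lambda^{m-n-1}$, $|B|\le b|A|$ and $|\kappa|\le1/\lambda$.
\end{lem}

\begin{proof}
We have $d_{i+1}=\mp ad_i+bd_{i-1}$. Adding one step at the beginning replaces $(A,B)$ by $(\mp aA+B,\,bA)$, which gives the bounds on $A$ and $B$ by induction. Write $d_i=A_id_{n+1}+B_id_n$. Induction on $i$ gives $|A_{i+1}|\ge\lambda|A_i|$ and $|A_iB_{i-1}-A_{i-1}B_i|=b^{i-n-1}$. Take $\kappa=A_{m-1}/A_m$.
\end{proof}

A nondegenerate continuum that folds at no time $n<m$ is called an \emph{$m$-segment}, and its \emph{width} means $w_m$. Let $n\to-\infty$ in Lemma \ref{lem:linear}. We see that $x_m$ parametrizes an $m$-segment, and that for $i\le m$ the coordinate $x_{i-1}$ is an affine function of $x_i$ with slope at most $1/\lambda$ in modulus. We say that the segment lies \emph{over} the range of $x_m$. For example, $f^n(J)$ is a $(-n)$-segment.

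The \emph{distance} between two $m$-segments over the same interval is the maximum of $|x_{m-1}-y_{m-1}|$ over the pairs with $x_m=y_m$. The following is immediate from \eqref{e:rec}.
\begin{enumerate}
\item[(H)] Let two $m$-segments lie over the same interval, at distance at most $\sigma$, and suppose that they do not fold at time $m$. Then they are $(m+1)$-segments over intervals whose corresponding endpoints differ by at most $b\sigma$. Over the common part, their distance is at most $b\sigma$.
\end{enumerate}
We also need the shape of a fold. Suppose that $K$ does not fold at times $n+1,\dots,m-1$, and that $x_{n-1}=\mathrm{const}+\kappa x_n+O(\omega)$ on $K$, with $|\kappa|\le1$. By Lemma \ref{lem:linear},
\begin{equation}\label{e:fold}
x_m=\mathrm{const}-aA\bigl(|x_n|+\nu x_n+O(\omega)\bigr)\ \text{ on } K,\qquad\text{where } |\nu|\le2b .
\end{equation}

Let $I_0=[1-a+6b,\,1-2b]$.

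\begin{lem}\label{lem:growth}
For $0<\rho<1/2$ there is $T(\rho)=O(\log(1/\rho))$ with the following property. For each $t\ge T(\rho)$, every $n$-segment of width at least $\rho$ contains an $(n+t)$-segment over $I_0$ whose distance from the corresponding part of $f^{-(n+t)}(J)$ is at most $3b^{t-T(\rho)}$.
\end{lem}

\begin{proof}
Move forward in time, keeping the longer side at each fold. Since $\lambda^2/2>1.1$, within $O(\log(1/\rho))$ steps the chosen segments fold at two consecutive times. At the second of them the segment covers $[0,1-2b]$. An $i$-segment over $[0,1-2b]$ is an $(i+1)$-segment covering $I_0\supset[0,1-2b]$. So from then on we can keep positive signs. The estimate of the distance follows from Lemma \ref{lem:linear}.
\end{proof}

\subsection{Growth of length}

For a subarc $\alpha$ of a segment, let $V_n(\alpha)$ be the total variation of $x_n$ along $\alpha$. For $n\ge0$, let $\ell_n$ be the supremum of $V_n$ over all $0$-segments. Then $\ell_0\ge1$ and $\lambda\ell_n\le\ell_{n+1}\le3\ell_n$, because the same inequalities hold for $V_n$ on each $0$-segment.

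\begin{lem}\label{lem:length}
There is a universal $\theta>0$ such that the following hold for $n\ge0$.
\begin{enumerate}[(1)]
\item A $0$-segment of width $r$ has $V_n=O(r^\theta\ell_n)$.
\item For each $\rho>0$ there is $c>0$ such that every $0$-segment of width at least $\rho$ contains at least $c\ell_n$ non-overlapping subarcs with $w_n\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $r\le1/100$. Let $t$ be the largest integer with $3^t\le r^{-1/2}$. If $n<t$, then $V_n\le r^{1/2}$. Otherwise, by Lemma \ref{lem:width}(2), the segment is a union of at most $2^{t/2+1}$ $t$-segments. So $V_n\le2^{t/2+1}\ell_{n-t}\le2(\sqrt2/\lambda)^t\ell_n$.

(2) Let $e_n(\sigma)$ be the supremum of $|V_n(\alpha)-V_n(\beta)|$ over pairs of $0$-segments over a common interval at distance at most $\sigma$. Split both segments at $x_0=0$ and apply (H) and (1). This gives
$$e_0(\sigma)=0,\qquad e_n(\sigma)\le2e_{n-1}(b\sigma)+O\bigl((b\sigma)^\theta\ell_{n-1}\bigr).$$
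All distances are at most $3$, and summing gives $e_n(3)=O(b^\theta\ell_n)$. By \eqref{e:rec}, any $0$-segment lies over a subinterval of $I_0$ after two ends of width $O(b)$ are removed. Hence every segment $\alpha$ over $I_0$ has $V_n(\alpha)\ge\ell_n-O(b^\theta\ell_n)\ge\ell_n/2$.

Call the maximal $i$-segments in $\alpha$ the \emph{pieces} at time $i$, and call a piece \emph{long} if its width exceeds $1/10$. There are at most $10\ell_i\le10\lambda^{i-n}\ell_n$ long pieces at time $i\le n$. By Lemma \ref{lem:width}(2), each of them is the last long ancestor of $O(2^{(n-i)/2})$ pieces at time $n$. Since $\lambda>\sqrt2$, there are $O(\ell_n)$ pieces at time $n$. Their widths are at most $3$ and add up to at least $\ell_n/2$. So (2) holds for $\alpha$. The general case follows from Lemma \ref{lem:growth}, and from Lemma \ref{lem:width}(1) for bounded $n$.
\end{proof}

\subsection{Diophantine parameters}

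From now until the end of Section \ref{sec:homeo}, all parameters belong to $\D$. If a continuum $K$ folds at times $n$ and $n+t$, then \eqref{e:dioph} gives
\begin{equation}\label{e:sparse}
w_{n+t}(K)\ge c_*e^{-t}.
\end{equation}
Therefore there is $r_0>0$ such that the following hold for $r\le r_0$.
\begin{enumerate}
\item[(D1)] If $w_m(K)\le r$, then any two times up to $m$ at which $K$ folds differ by at least $\frac12\log(1/r)$.
\item[(D2)] If $z_m=0$ and $|x_m|,|x_{m-1}-z_{m-1}|\le2r$, then $x$ and $z$ have the same nonzero signs at all times $m+t$ with $1\le t\le\frac13\log(1/r)$.
\end{enumerate}

\begin{lem}\label{lem:lap}
If $r_0$ is small enough, every continuum $K\subset\Lambda$ with $0<w_m(K)\le r_0$ contains an $m$-segment of width at least $\frac9{10}w_m(K)$.
\end{lem}

\begin{proof}
Let $n_1>n_2>\dots$ be the times before $n_0=m$ at which $K$ folds, and put $r_k=w_{n_k}(K)$ for $k\ge1$. By (D1) and Lemma \ref{lem:width}(3), $r_k\le20r_0\cdot10^{-k}$. By (D1) and Lemma \ref{lem:linear}, formula \eqref{e:fold} holds on $K$ between the times $n_k$ and $n_{k-1}$, with $\omega=r_k^2$.

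Suppose that a subcontinuum $K'\subset K$ has width at least $(1-\eps)r_k$ at time $n_k$, where $\eps\le1/10$. Let $[-u,v]$ be the range of $x_{n_k}$ on $K$. Suppose, say, that the maximum of $|x_{n_k}|+\nu x_{n_k}$ is attained at $v$; it is at least $0.49r_k$. By boundary bumping, $K'$ contains a continuum $K''$ on which $x_{n_k}\ge0$ and on which $x_{n_k}$ covers $[\eps r_k,v-\eps r_k]$. By \eqref{e:fold},
$$w_{n_{k-1}}(K'')\ge\bigl(1-5\eps-O(r_k)\bigr)w_{n_{k-1}}(K).$$
Start with $K'=K$ at time $n_k$ and repeat this step. Since $\sum5^kr_k=O(r_0)$, we obtain a subcontinuum that does not fold at the times in $[n_k,m)$ and has $w_m\ge\frac9{10}w_m(K)$. If there are infinitely many $n_k$, take a Hausdorff limit as $k\to\infty$.
\end{proof}

A continuum of larger width contains one of width $r_0$, so it contains an $m$-segment of width at least $r_0/2$.

\section{Rigidity of coupled arcs}\label{sec:couple}

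A \emph{coupling} is a path $t\mapsto(x(t),y(t))$ in $\Lambda\times\Lambda$ such that each of $x(t)$ and $y(t)$ moves weakly monotonically along an arc. Homeomorphisms carry couplings to couplings. A coupling is \emph{$\delta$-close at time $n$} if $|x_n-y_n|\le\delta$ for all its pairs $(x,y)$. For two $m$-segments over the same interval, the pairs with $x_m=y_m$ form their \emph{linear coupling}.

The next proposition has no analogue for $b=0$, where the two sides of a fold have exactly the same future.

\begin{prop}\label{prop:couple}
There are $\delta_0,C>0$ such that the following holds for $\delta\le\delta_0$ and $N(\delta)=\lceil C\log(1/\delta)\rceil$. If a coupling is $\delta$-close at times $1,\dots,N(\delta)$ and one of its arcs has $w_0\ge\delta/200$, then it is $\delta/4$-close at time $0$.
\end{prop}

\begin{proof}
We take $\delta$ small throughout. Suppose that some pair has $|x_0-y_0|>\delta/4$. Pass to a subcoupling containing this pair on which both arcs have $w_0\le\delta/200$, with equality for one of them, say the first. Then $|x_0-y_0|\ge\delta/5$ for all pairs.

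\medskip\noindent{\bf Step 1: two parallel segments.}
By Lemmas \ref{lem:lap} and \ref{lem:growth}, for some $m\ge7$ with $m=O(\log(1/\delta))$ the first arc contains an $m$-segment over $[-r_0/3,r_0/3]$. Apply Lemma \ref{lem:lap} to the arc coupled with it. After restricting the coupling again, its arcs are $m$-segments $\alpha$ and $\beta$ that both cover $[-r_0/5,r_0/5]$. They are traversed in the same direction.

For $|u|\le r_0/5$, let $\alpha(u)$ and $\beta(u)$ be the points with $m$-th coordinate $u$, and let $s(u)=\alpha(u)_{m-1}-\beta(u)_{m-1}$. A partner of $\alpha(u)$ differs from $\beta(u)$ by at most $\delta$ at time $m$, hence by at most $\lambda^{-m}\delta\le\delta/10$ at time $0$. So $|\alpha(u)_0-\beta(u)_0|\ge\delta/10$, and therefore
$$(b/3)^m\delta/10\le|s(u)|\le2\delta .$$
Exchanging the names of $\alpha$ and $\beta$ if necessary, we may assume $\sigma:=s(0)>0$. The affine function $s$ does not vanish, so $0<s\le2\sigma$. We now shift time so that $m=0$.

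\medskip\noindent{\bf Step 2: the segment $\alpha$ turns later than $\beta$.}
Let $z=\alpha(0)$, $z^*=\beta(0)$ and $k=\lfloor\frac17\log(1/\delta)\rfloor$. By (D2), all points of $\alpha$ and $\beta$ with $|x_0|\le2\delta^{1/2}$ have the same signs at times $1,\dots,k$. Since $z_1-z_1^*=b\sigma$, on these points
$$\frac{z_k-x_k}{A}=
\begin{cases}a(|x_0|+\nu x_0)&\text{on }\alpha,\\ b\sigma+a(|x_0|+\nu^*x_0)&\text{on }\beta,\end{cases}$$
where $|A|\ge\lambda^{k-1}$ and $|\nu|,|\nu^*|\le2b$. Let $\beta^\pm$ be the part of $\beta$ with $0\le\pm x_0\le\delta^{1/2}$. For $y\in\beta^\pm$, let $\pi^\pm(y)$ be the point of $\alpha$ with $0\le\pm x_0\le2\delta^{1/2}$ that has the same $k$-th coordinate as $y$. The points $z^\pm=\pi^\pm(z^*)$ bound a subarc of $\alpha$ that neither $\pi^+$ nor $\pi^-$ enters, and
\begin{equation}\label{e:hair}
V_n([z^-,z^+])\ge2b\sigma\lambda^{n-1}\qquad(n\ge k).
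\end{equation}
Put $R=\delta^{0.9}$, and let $n^*$ be the least $n\ge k$ with $b\sigma\lambda^{n-1}>R$. By Step 1, $n^*\le K\log(1/\delta)$, where $K=O(\log(1/b))$ does not depend on $\delta$. We choose $C$ so that $N(\delta)\ge m+n^*$.

Let $d=\pi^\pm(y)-y$. Since $d_k=0$, Lemma \ref{lem:linear} gives $|d_i|\le b|d_{i-1}|$ for $0\le i\le k$. Also $|d_{-1}|\le2\sigma+|d_0|$. Hence $|d_i|\le3\sigma b^{i+1}\le\delta$ for $0\le i\le k$. If $k<n\le n^*$, then $b\sigma\lambda^{n^*-2}\le R$, and so
$$|d_n|\le3\sigma b^k(a+b)^{n^*}\le3\sigma\lambda^{n^*}b^ke^{2bn^*}\le12\,b^{k-1}R\,\delta^{-2bK}\le\delta .$$
The last inequality holds because $bK$ is small and $b^k\le\delta^{\frac18\log(1/b)}$.

Let $\Gamma^\pm$ consist of the pairs $(x,\pi^\pm(y))$, where $(x,y)$ belongs to our coupling and $y\in\beta^\pm$. This is a coupling of two subarcs of $\alpha$ traversed in the same direction. It is $2\delta$-close at times $0,\dots,n^*$, and its second arc has $V_n\ge\delta^{1/2}/2$ for all $n\ge0$.

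\medskip\noindent{\bf Step 3: a segment cannot slide along itself.}
We claim that $V_n([x,\tilde x])\le R$ for all $(x,\tilde x)\in\Gamma^\pm$ and $0\le n\le n^*$. This is clear for $n=0$. If it holds for $n-1$, then $V_n([x,\tilde x])\le3R$ for all pairs. Suppose that some pair has $V_n([x,\tilde x])>R$.

Parametrize $\alpha$ by the variation $t$ of $x_n$. Then $x_n=F(t)$, where $F$ is piecewise linear with slopes $\pm1$. By (D1), a subarc with $V_n\le\delta^{1/2}$ folds at no more than $4K+1$ times in $[0,n]$. So $F$ has at most $P=2^{4K+1}$ laps on it.

Write the pairs of $\Gamma^\pm$ as $(t,\tilde t)$. Starting from the bad pair, follow $\Gamma^\pm$ in one of the two directions until $\tilde t$ has moved by $\delta^{1/2}/10$. This path splits into at most $2P$ parts, on each of which both $t$ and $\tilde t$ stay in single laps. Since $|F(t)-F(\tilde t)|\le2\delta$, the difference $t-\tilde t$ changes by at most $4\delta$ on each part. Thus $|t-\tilde t|\ge R-8P\delta>2\delta$ along the whole path. On the other hand, $\tilde t$ travels a distance of at least $\delta^{1/2}/(10P)>6R$ within one lap. Halfway through, $t$ lies in the same lap, so $|t-\tilde t|=|F(t)-F(\tilde t)|\le2\delta$. This contradiction proves the claim.

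Let $x^*$ be a partner of $z^*$. Then $(x^*,z^\pm)\in\Gamma^\pm$, so $V_{n^*}([z^-,z^+])\le2R$. This contradicts \eqref{e:hair}.
\end{proof}

We may assume $\delta_0\le r_0\le1/100$.

\begin{cor}\label{cor:close}
There is $\eps_0>0$ with the following property. Let $\phi,\psi$ be homeomorphisms from a continuum $Y$ onto $\Lambda$ at uniform distance at most $\eps_0$. Then
$$\sum_{k\ge0}\ \sup_{y\in Y}|f^{-k}(\phi(y))-f^{-k}(\psi(y))|<\infty .$$
\end{cor}

\begin{proof}
Let $e_k=\sup_y|\phi(y)_{-k}-\psi(y)_{-k}|$. Every point of the dense set $W^u_X$ lies in an arc $f^n(J)$ with $w_{-k}\ge1$. Apply Proposition \ref{prop:couple} to the coupling of this arc with its image under $\psi\circ\phi^{-1}$. We get that, for $\delta\le\delta_0$,
$$e_{k-1},\dots,e_{k-N(\delta)}\le\delta\quad\Longrightarrow\quad e_k\le\delta/4 .$$
For small $\eps_0$ the hypothesis holds with $k=0$ and $\delta=\delta_0$. So $e_k\le\delta_0/4$ for all $k\ge0$. Using $\delta=4^{-l}\delta_0$ successively, we obtain $e_k\le4^{-l}\delta_0$ for $k\ge Cl^2$.
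\end{proof}

\section{Homeomorphisms between attractors}\label{sec:homeo}

Let $h:\Lambda\to\Lambda'$ be as in Theorem \ref{thm:rigid}. We use $h$ to identify $\Lambda'$ with $\Lambda$. Each point then has two sequences of coordinates, $(x_n)$ for $f$ and $(x'_n)$ for $g$. Primes refer to $g$, and we speak of $f$-segments and $g$-segments. The roles of $f$ and $g$ can be exchanged in every statement of this section.

To compare times in the two systems, put
$$\tau(n)=\log\ell_n,\qquad\tau'(k)=\log\ell'_k\qquad(n,k\ge0).$$
Both sequences start in $[0,1]$ and have increments between $\log1.4$ and $\log3$.

\subsection{Segments in the other coordinates}

\begin{lem}\label{lem:scale}
For each $\eps>0$ there is $C$ with the following property. If $n,k\ge0$, $\alpha$ is an $f$-segment at time $-n$ of width $r$, and $w'_{-k}(\alpha)\ge\eps$, then
$$\tau'(k)\le\tau(n)-\theta\log(1/r)+C .$$
\end{lem}

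\begin{proof}
By Lemmas \ref{lem:lap} and \ref{lem:length}(2), applied to $g$, the arc $\alpha$ contains at least $c\ell'_k$ non-overlapping subarcs with $w'_0\ge c$. By uniform continuity of $h$, each has $w_0\ge c'$. So $cc'\ell'_k\le V_0(\alpha)=O(r^\theta\ell_n)$, by Lemma \ref{lem:length}(1).
\end{proof}

Put $\gamma=\min(\theta/2,1/8)$. We now show that parallel $f$-segments remain close in the past of $g$.

\begin{prop}\label{prop:transfer}
For each $\delta\le\delta_0'$ there is $\sigma_0>0$ with the following property. Let $n,k\ge0$ and $\sigma\le\sigma_0$. Let $\alpha,\beta$ be $f$-segments at time $-n$, over the same interval and at distance at most $\sigma$. Suppose that
$$\tau'(k)\ge\tau(n)-\gamma\log(1/\sigma)$$
and that one of $\alpha,\beta$ has $w'_{-k}\ge\delta$. Then $|x'_{-k}-y'_{-k}|\le\delta$ for all pairs $(x,y)$ of their linear coupling.
\end{prop}

\begin{proof}
Let $M=N'(\delta)+140$ and $u=4M$. We argue by induction on $k$, for all $n$ and $\sigma$ at once. Our conditions on $\sigma_0$ will not depend on $k$.

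If $k\le M$, the hypothesis gives $1.4^n\le C\sigma^{-\gamma}$. Then $|x-y|\le2\cdot3^n\sigma\le C\sigma^{1/2}$, and the conclusion follows from uniform continuity of $h$.

Let $k>M$ and fix a pair $(x,y)$. Choose linearly coupled subsegments $K\ni x$ and $K^*\ni y$ that both have $w'_{-k}\le\delta/10$, with equality for one of them, say $K$. By Lemma \ref{lem:lap}, $K$ contains a $g$-segment $K_1$ at time $-k$ with $w'_{-k}(K_1)\ge0.09\,\delta$. Since $\gamma<\theta$, Lemma \ref{lem:scale} shows that for small $\sigma_0$,
\begin{equation}\label{e:negl}
\text{subsegments of $\alpha$ or $\beta$ with $w_{-n}\le2\sigma$ have $w'_{-k}\le\delta/200$.}
\end{equation}

We will find $\tilde n\in\{n,n-u\}$ and $f$-segments $K_2\subset K_1$ and $K_2^*\subset\beta$ at time $-\tilde n$, over the same interval and at distance at most $\sigma$, such that:
\begin{enumerate}[(i)]
\item $\tau'(k-M)\ge\tau(\tilde n)-\gamma\log(1/\sigma)$;
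\item $w'_{-k}(K_2)\ge\delta/100$;
\item for each point of $K_2$, its new partner in $K_2^*$ and its old partner in $K^*$ differ by at most $\delta/200$ in the coordinate $x'_{-k}$.
\end{enumerate}
If (i) holds with $\tilde n=n$, take $K_2=K_1$ and keep the coupling.

Otherwise $\tau'(k)\le\tau(n)-\gamma\log(1/\sigma)+M\log3$. For small $\sigma_0$ this forces $n\ge u$. Apply Lemma \ref{lem:scale} to the $g$-segment $K_1$, with $f$ and $g$ exchanged. For small $\sigma_0$ it shows that $w_{-n+u}(K_1)$ is as small as we wish. By \eqref{e:sparse}, $K_1$ then folds for $f$ at most once in $[-n,-n+u]$. So $K_1$ contains an $f$-segment at time $-n+u$ with $w'_{-k}\ge0.045\,\delta$. Apply (H) $u$ times to this segment and its partner, each time restricting to the common interval. Measured at time $-n$, we remove at most $\sigma$ at each end and move each partner by at most $\sigma$. So \eqref{e:negl} gives (ii) and (iii). Condition (i) holds with $\tilde n=n-u$, because $u\log1.4\ge M\log3$.

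By (ii) and Lemma \ref{lem:width}(3), $w'_{-i}(K_2)\ge\delta/200$ for $i\le k$, and $w'_{-i}(K_2)\ge\delta$ for $i\le k-140$. By (i) and the induction hypothesis, the linear coupling of $K_2$ and $K_2^*$ is $\delta$-close for $g$ at the times $-i$ with $k-M\le i\le k-140$. Now apply Proposition \ref{prop:couple} for $g$ successively at the times $-k+139,\dots,-k$. It shows that this coupling is $\delta/4$-close at time $-k$. Therefore $|x'_{-k}-y'_{-k}|\le\frac\delta{10}+\frac\delta4+\frac\delta{200}+\frac\delta{10}<\delta$.
\end{proof}

\subsection{Arcs near the fixed point}\label{sec:fixed}

Lemma \ref{lem:scale} says that an $f$-segment cannot be too large for $g$. It could still be too small, if $g$ folds it many times. We first exclude this for one family of segments.

The left part of $J$ contains a homoclinic point $Q$ with $Q_0=-1/(1+a)+O(b)$ and $Q_i>0$ for $i\ne0$; it is the point $A^0$ of \cite{BS1}. Choose $\eta\le1/200$ so that $X_0>10\eta$ and $|Q_i|>10\eta$ for all $i$. For $n\ge0$, the arc $f^n([X,Q])$ is a $(-n)$-segment of width at least $0.6$. By Lemma \ref{lem:width}(3) it has $w_0>1/30$. Let $E_0$ and $E_1$ be its two end subarcs with $w_0=\eta$; they are disjoint. They have the following property.
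\begin{enumerate}
\item[(E)] Let $0<\eta_1\le\eta$, and let $S$ be an arc that meets $E_0\cup E_1$ and has $w_0(S)\ge\eta_1$. If $k\ge0$ is the largest integer with $w_{-k}(S)\ge\eta_1$, then $S$ is a $(-k)$-segment. In particular, the endpoints of $S$ differ by at least $\eta_1$ at time $-k$.
\end{enumerate}
Indeed, suppose $S$ meets $E_j$. The continuum $S\cup E_j$ has $w_{-k}\le3\eta_1+2\eta\le5\eta$, so its width is at most $10\eta$ at all earlier times. It contains $X$ or $f^n(Q)$, so it cannot fold at those times.

By uniform continuity and Lemma \ref{lem:lap}, each $E_j$ contains a $g$-segment $B_j$ at time $0$ with $w'_0(B_j)\ge\eta_1$ and $w_0(B_j)\ge\eta_1$. Here $\eta_1\in(0,\eta]$ does not depend on $n$. Let $A_n$ be the smallest subarc of $f^n([X,Q])$ containing $B_0\cup B_1$. It is an $f$-segment at time $-n$ of width at least $1/2$.

\begin{lem}\label{lem:straight}
There is $r_1>0$ such that, for every $n\ge0$, the arc $A_n$ is a $g$-segment of width at least $r_1$ at some time $-i\le0$.
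\end{lem}

\begin{proof}
In this proof, folds are folds for $g$. The arcs $B_j$ do not fold at negative times. So if $A_n$ folds at a time $-i<0$, there is a point $z$ with $z'_{-i}=0$ in the closure of $A_n\setminus(B_0\cup B_1)$.

We first show that $A_n$ folds at only finitely many negative times. Suppose that it folds at time $-i$, with $i$ large. Since $w'_{-i}(A_n)\le C_n1.04^{-i}$, by \eqref{e:sparse} there is no other fold within $i/100$ steps of $-i$. Put $m=-i+\lfloor i/100\rfloor$. By Lemma \ref{lem:linear}, formula \eqref{e:fold} holds on $A_n$ between the times $-i$ and $m$, with $\omega\le C(b')^{i/100}=o(3^{-i})$.

The outer half of $B_j$ contains a point $e_j$ at which $|x'_{-i}|\ge c3^{-i}$. By \eqref{e:fold}, the values of $x'_m$ at $e_0$ and $e_1$ lie on the same side of $z'_m$. So one of the points $e_j$ has the same $x'_m$ as some point of $A_n$ on the other side of $z$. By Lemma \ref{lem:linear}, these two points are within $C3^i(b')^{i/100}$ of each other in $\Lambda'$. This tends to zero as $i\to\infty$. But the outer half of $B_j$ is at a positive distance from $A_n\setminus B_j$. Thus there are only finitely many folds.

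If $A_n$ does not fold at any negative time, take $i=0$. Otherwise let $-i$ be its earliest fold. Then $A_n$ is a $g$-segment at time $-i$ that crosses $0$. Let $v$ be the width of its shorter side. Let $r\in[2v,3v]$ be the width of the subsegment on which $|x'_{-i}|\le2v$. We show that $r$ is bounded below, independently of $n$.

Suppose that $r$ is small, and put $t=\lfloor\frac13\log(1/r)\rfloor$. The shorter side contains $B_0$ or $B_1$, so $3^ir\ge\eta_1$, and hence $i\ge t$. By (D2) and \eqref{e:fold}, the two halves of our subsegment are $g$-segments at time $-i+t$ that leave their common endpoint in the same direction. Let $\alpha$ be the half with the smaller width at that time, and let $\beta$ be the part of the other half over the same interval. Then $\alpha$ is an entire side of $A_n$. So it contains $B_0$ or $B_1$, and $w'_{-i}(\alpha)\ge r/3$. By Lemma \ref{lem:linear}, the distance between $\alpha$ and $\beta$ is at most
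$$\sigma=r^D,\qquad D=\tfrac14\log(1/b').$$

Apply (E) to $S=\alpha\cup\beta$, and let $k$ be the integer it provides. By Lemma \ref{lem:width}(3), $w'_{-i+s}(\alpha)>1/30$ for some $s=O(\log(1/r))$. If $s\le i$, Lemma \ref{lem:scale} applied to the $f$-segment $\alpha$ gives $\tau'(i-s)\le\tau(k)+C$. If $s>i$, then $\tau'(i)=O(\log(1/r))$. In both cases, since $b_0$ and $r$ are small,
$$\tau(k)\ge\tau'(i)-O(\log(1/r))-C\ge\tau'(i-t)-\gamma\log(1/\sigma).$$
One of $\alpha,\beta$ has $w_{-k}\ge\eta_1/2$. Apply Proposition \ref{prop:transfer}, with $f$ and $g$ exchanged and $\delta=\min(\delta_0,\eta_1/2)$. The linear coupling of $\alpha$ and $\beta$ pairs the two endpoints of $S$, so they differ by at most $\eta_1/2$ at time $-k$. This contradicts (E).
\end{proof}

Call a pair of integers $n,j\ge0$ \emph{matched} if $|\tau(n)-\tau'(j)|\le2$. Every $n$ is matched with some $j$, and conversely.

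\begin{prop}\label{prop:uniform}
For each $\rho>0$ there is $c(\rho)>0$ such that, for every matched pair $(n,j)$ and every continuum $K$, $w_{-n}(K)\ge\rho$ implies $w'_{-j}(K)\ge c(\rho)$.
\end{prop}

\begin{proof}
Let $i$ be given by Lemma \ref{lem:straight}. The arc $A_n$ is a segment of definite width both for $f$ at time $-n$ and for $g$ at time $-i$. Lemma \ref{lem:scale}, used in both directions, gives $|\tau(n)-\tau'(i)|\le C$. So by Lemma \ref{lem:width}(1) there is $c_1>0$ with $w'_{-j}(A_n)\ge c_1$ for all matched $(n,j)$.

Let $\delta=\min(\delta_0',c_1/4)$, and fix $\sigma\le\sigma_0$ with $\gamma\log(1/\sigma)\ge2$. By Lemmas \ref{lem:lap} and \ref{lem:growth}, there is $t=t(\rho)$ such that, if $n\ge t$, then $K$ contains an $f$-segment at time $-n+t$ over the same interval as $A_{n-t}$ and at distance at most $\sigma$ from it. Let $\tilde\jmath$ be matched with $n-t$. Proposition \ref{prop:transfer} gives $w'_{-\tilde\jmath}(K)\ge c_1-2\delta\ge c_1/2$. Since $|j-\tilde\jmath|$ is bounded, the claim follows. For $n<t$ it follows from uniform continuity of $h^{-1}$.
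\end{proof}

\subsection{Building the conjugacy}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Consider the homeomorphisms
$$G_{n,j}=g^{-j}\circ h\circ f^n:\Lambda\to\Lambda',\qquad(n,j)\text{ matched}.$$
We claim that this family is totally bounded in the uniform metric.

Fix $\eps>0$. By Proposition \ref{prop:uniform}, with $f$ and $g$ exchanged, there is $\rho\le r_0/2$ such that every $G_{n,j}$ maps continua with $w_0\le2\rho$ to sets of diameter at most $\eps$. Every $x\in\Lambda$ lies in a continuum with $w_0=2\rho$. By Lemma \ref{lem:lap}, this continuum contains a $0$-segment $\alpha$ over an interval of a fixed grid of step $\rho/2$.

Let $\delta=\min(\eps,\delta_0',c(\rho/2)/3)$, and fix $\sigma\le\sigma_0$ with $\gamma\log(1/\sigma)\ge2$. Over each grid interval choose a finite $\sigma$-dense family of $0$-segments, and let $\beta$ be a member at distance at most $\sigma$ from $\alpha$. By Proposition \ref{prop:uniform}, we may apply Proposition \ref{prop:transfer} to $f^n(\alpha)$ and $f^n(\beta)$, with $k=j$ and $k=j+1$. So $G_{n,j}$ maps the left endpoints of $\alpha$ and $\beta$ to points within $2\eps$ of each other.

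Thus there is a finite set $Y\subset\Lambda$ such that for each $x\in\Lambda$ some $y\in Y$ satisfies $|G_{n,j}(x)-G_{n,j}(y)|\le3\eps$ for all matched $(n,j)$. This proves the claim. By symmetry, the family of inverses is totally bounded as well.

Hence there are matched pairs $(n,j)$ and $(n+p,j+q)$, with $p,q\ge1$, such that $G=G_{n,j}$ and $g^{-q}Gf^p=G_{n+p,j+q}$ are close enough for Corollary \ref{cor:close}, and so are their inverses. Put $H_l=g^{-lq}Gf^{lp}$. The uniform distance between $H_{l+1}$ and $H_l$ equals the uniform distance between $g^{-lq}(g^{-q}Gf^p)$ and $g^{-lq}G$. By Corollary \ref{cor:close}, these distances are summable. The same holds for the inverses.

So $H_l$ converges uniformly to a homeomorphism $H_\infty$, and $g^{-q}H_\infty f^p=H_\infty$. The uniform distance between $g^{-k}H_\infty$ and $g^{-k}G$ is bounded by the tail, from $k$ on, of the series in Corollary \ref{cor:close}, so it tends to zero. Since $h=g^jGf^{-n}$, the map $H=g^jH_\infty f^{-n}$ has the required properties.
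\end{proof}

\subsection{There are no unimodal models}

\begin{proof}[Proof of Theorem \ref{thm:unimodal}]
Suppose that $\Lambda$ is homeomorphic to the inverse limit of unimodal maps $\phi_i:Y_{i+1}\to Y_i$, and let $\pi_i:\Lambda\to Y_i$ be the projections. The diameters of their fibers tend to zero. Put $\eta_1=\eta/2$ and $\delta=\min(\delta_0,\eta_1/2)$, and let $c$ be given by Lemma \ref{lem:length}(2) for $\rho=1/2$. Fix $i_0$ so large that the fibers of $\pi_{i_0}$ have diameter less than $\min(\eta/4,c/2)$, and any two points in a fiber differ by at most $\delta$ at the times $1,\dots,N(\delta)$.

Let $E_0,E_1\subset f^n([X,Q])$ be as in Section \ref{sec:fixed}. Each map $\phi_i:\pi_{i+1}(E_j)\to\pi_i(E_j)$ has a lap that is mapped onto $\pi_i(E_j)$. Composing the inverse branches, we find an arc $B_j\subset E_j$ that $\pi_{i_0}$ maps homeomorphically onto $\pi_{i_0}(E_j)$. Then $w_0(B_j)\ge\eta_1$. Let $A$ be the smallest subarc of $f^n([X,Q])$ containing $B_0\cup B_1$.

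Say that $A$ folds at level $i\ge i_0$ if the turning point of $\phi_i$ is interior to $\pi_{i+1}(A)$. In that case $\pi_i|_A$ has a global extremum at a point $z$ in the closure of $A\setminus(B_0\cup B_1)$. So some fiber of $\pi_i$ contains an endpoint of $A$ and a point on the other side of $z$. This is impossible for large $i$.

If $A$ folds at some level, let $i$ be the largest one. Then $\pi_{i+1}$ is injective on $A$. One entire side $\alpha$ of $z$ is coupled, by equality of $\pi_i$, with an arc $\beta$ on the other side. This coupling is $\delta$-close at the times $1,\dots,N(\delta)$, and $\alpha$ contains $B_0$ or $B_1$. Let $k$ be given by (E) for $S=\alpha\cup\beta$. By Lemma \ref{lem:width}(3), at each time in $[-k,0]$ one of $\alpha,\beta$ has width at least $\eta_1/4$. Proposition \ref{prop:couple}, applied repeatedly, shows that the coupling is $\delta$-close at time $-k$. This contradicts (E).

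So $\pi_{i_0}$ is injective on $A$. But $A$ contains at least $c\ell_n$ non-overlapping subarcs with $w_0\ge c$. By compactness and the choice of $i_0$, the lengths of their images in $Y_{i_0}$ are bounded below. For large $n$ this is impossible.
\end{proof}

\section{Dependence on the parameter}\label{sec:par}

Fix $b\in(0,b_0)$. A \emph{sign sequence} of $z\in\Lambda_{a,b}$ is a sequence $\epsilon_i=\pm1$ with $\epsilon_iz_i=|z_i|$. For any signs $\epsilon_i$, the linear system
\begin{equation}\label{e:formal}
\zeta_{i+1}+a\epsilon_i\zeta_i-b\zeta_{i-1}=1
\end{equation}
is diagonally dominant, since $a-1-b>1/3$. So it has a unique bounded solution, either on $\Z$ or on a finite interval with zero boundary values. The solution satisfies $|\zeta_i|\le3$ and $|\dot\zeta_i|\le9$, where the dot denotes $\partial/\partial a$. Each $\zeta_i$ depends continuously on the signs, in the product topology. Differentiating \eqref{e:formal} gives
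$$\dot\zeta_{i+1}=-\epsilon_i\zeta_i-a\epsilon_i\dot\zeta_i+b\dot\zeta_{i-1}.$$

\begin{lem}\label{lem:transv}
Let $z\in\Lambda_{a,b}$ have $z_0=0$, and let $(\epsilon_i)$ be a sign sequence of $z$. Suppose that $|v_0|,|v_1|\le9$, that $v_1\ge-10^{-3}$, and that
$$\bigl|v_{i+1}+|z_i|+a\epsilon_iv_i-bv_{i-1}\bigr|\le10^{-3}\qquad(1\le i<n).$$
Then $|v_i|\ge1$ for $3\le i\le n$, and $|v_{i+1}|\ge|v_i|+0.1$ for $4\le i<n$.
\end{lem}

\begin{proof}
Up to $O(b)$, we have $z_1=1$, $z_2=1-a$ and $z_3=1+a-a^2$; the last is positive for $a\le8/5$. So, up to errors of at most $0.02$,
$$v_2=-1-av_1,\qquad v_3=1-2a-a^2v_1,$$
and $v_4=(3a+1)(a-1)+a^3v_1$ if $a\le8/5$. Take $i=4$ if $a\le8/5$, and $i=3$ otherwise. Then $|v_i|\ge|v_{i-1}|$ and $(a-1)|v_i|\ge1.25$. These two inequalities give $|v_{i+1}|\ge(a-b)|v_i|-1.11\ge|v_i|+0.1$, so they persist by induction.
\end{proof}

\subsection{Diophantine parameters are typical}

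\begin{proof}[Proof of Theorem \ref{thm:ae}]
Let $U(n,\eps)$ be the set of $a$ for which some $z\in\Lambda_{a,b}$ has $z_0=0$ and $|z_n|\le\eps$. For small $\eps$ it is empty when $n=1,2$. Let $n\ge3$ and $k\ge2$, and suppose that $2\cdot3^nb^{k-1}\le\eps\le10^{-3}$.

Given signs $(\epsilon_i)_{-k<i<n}$, solve \eqref{e:formal} for $-k<i<0$ with $\zeta_{-k}=\zeta_0=0$, and continue the solution forward to time $n$. Then $\zeta_n$ is a rational function of $a$ of degree $O(n+k)$. Suppose that $a\in U(n,\eps)$ is witnessed by a point $z$ with these signs. The computation in Lemma \ref{lem:linear} gives $|z_{-1}-\zeta_{-1}|\le2b^{k-1}$, so $|z_i-\zeta_i|\le\eps$ for $0\le i\le n$. Also $\dot\zeta_0=0$ and $\dot\zeta_1=O(b)$. By Lemma \ref{lem:transv}, $|\dot\zeta_n(a)|\ge1$, while $|\zeta_n(a)|\le2\eps$. The function $\zeta_n$ has $O(n+k)$ intervals of monotonicity. Summing over the signs,
$$\operatorname{Leb}U(n,\eps)=O\bigl((n+k)2^{n+k}\eps\bigr).$$
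First fix $n$, take $\eps=2\cdot3^nb^{k-1}$ and let $k\to\infty$. This shows that $U(n,0)$ has measure zero. Next, for large $n$ take $k=\lceil n/10\rceil$ and $\eps=e^{-n}$. The resulting bounds are summable, since $2^{1.1}<e$. By the Borel--Cantelli lemma, almost every $a$ belongs to no $U(n,0)$ and to only finitely many $U(n,e^{-n})$. By compactness of $\Lambda_{a,b}$, such a parameter satisfies \eqref{e:dioph}.
\end{proof}

\subsection{Counting topological types}

\begin{proof}[Proof of Theorem \ref{thm:types}]
Write $f_a=L_{a,b}|_{\Lambda_{a,b}}$. Theorem \ref{thm:rigid} assigns a pair $(p,q)$ to each $a$ in the statement. If two values $a<\tilde a$ receive the same pair, then $f_a^p$ and $f_{\tilde a}^p$ are conjugate. So it suffices to show that this never happens.

Let $(\epsilon_i)$ be a sign sequence of a point $z\in\Lambda_{a,b}$ with $z_0=0$, and let $\zeta$ be the solution of \eqref{e:formal} on $\Z$; thus $\zeta(a)=z$. The sequence $\dot\zeta$ is bounded, so Lemma \ref{lem:transv} forces $\dot\zeta_1<-10^{-3}$. Since $\dot\zeta_1=-a\epsilon_0\dot\zeta_0+O(b)$, we get
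\begin{equation}\label{e:mono}
\epsilon_0\dot\zeta_0>0 .
\end{equation}

Call a periodic sequence of signs \emph{admissible at $a$} if it is a sign sequence of a point of $\Lambda_{a,b}$. This is a closed condition on $a$. We claim that it persists when $a$ increases slightly. By \eqref{e:mono}, the inequalities $\epsilon_i\zeta_i\ge0$ persist, so $\zeta$ remains a periodic orbit. It remains in the attractor, because every periodic orbit in $\Lambda_{a,b}$ other than $X$ meets the interior of $\Delta$. Indeed, two edges of $\Delta$ lie in $W^u_X$, and $x_0\le\frac14+O(b)$ on the third. By \eqref{e:rec}, an orbit that stays in the third edge has only negative signs. It would be the second fixed point, whose unstable manifold is unbounded, so that it cannot lie in the attractor. This proves the claim. Hence every periodic sequence admissible at $a$ is admissible at $\tilde a$.

Now take $z\in\Lambda_{\tilde a,b}$ with $z_0=0$, and periodic points converging to $z$. Along a subsequence, their sign sequences converge to a sign sequence $\epsilon$ of $z$. By \eqref{e:mono}, the corresponding solution has $\epsilon_0\zeta_0<0$ at some parameter $a''\in(a,\tilde a)$. By continuity, one of these periodic sign sequences is not admissible at $a''$. Hence it is not admissible at $a$.

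At a Diophantine parameter no periodic orbit has a zero coordinate, so periodic points correspond bijectively to admissible periodic sequences. Therefore $f_{\tilde a}^{pk}$ has more fixed points than $f_a^{pk}$ for some $k$, and $f_a^p$ and $f_{\tilde a}^p$ are not conjugate. The last assertion of the theorem now follows from Theorem \ref{thm:ae}.
\end{proof}

\subsection{Remarks}

We have not proved that one can take $p=q=1$ in Theorem \ref{thm:rigid}. Are Lozi maps with homeomorphic attractors always conjugate on them? Is every self-homeomorphism of $\Lambda_{a,b}$ asymptotic to a power of $L_{a,b}$?

Our proofs use both the smallness of $b$ and the Diophantine condition. The latter is what provides long straight segments inside arbitrary continua (Lemma \ref{lem:lap}). Do the theorems hold for all parameters in $\M$? Do they hold for the H\'enon attractors of Wang and Young \cite{WY}, whose critical orbits also satisfy a slow recurrence condition?

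Finally, Theorem \ref{thm:unimodal} excludes only unimodal bonding maps. Can a Lozi attractor be homeomorphic to an inverse limit of arbitrary interval maps?

\begin{thebibliography}{99}

\bibitem{ABC} A.\ Anu\v si\'c, H.\ Bruin, J.\ \v Cin\v c, \emph{The Core Ingram Conjecture for non-recurrent critical points}, Fund.\ Math.\ {\bf 241} (2018), 209--235.

\bibitem{B} M.\ Barge, \emph{Homoclinic intersections and indecomposability}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 101} (1987), 541--544.

\bibitem{BBS} M.\ Barge, H.\ Bruin, S.\ \v Stimac, \emph{The Ingram conjecture}, Geom.\ Topol.\ {\bf 16} (2012), 2481--2516.

\bibitem{BH} M.\ Barge, S.\ Holte, \emph{Nearly one-dimensional H\'enon attractors and inverse limits}, Nonlinearity {\bf 8} (1995), 29--42.

\bibitem{BSw} M.\ Barge, R.\ Swanson, \emph{Rigidity in one-dimensional tiling spaces}, Topology Appl.\ {\bf 154} (2007), 3095--3099.

\bibitem{BS1} J.\ Boro\'nski, S.\ \v Stimac, \emph{Densely branching trees as models for H\'enon-like and Lozi-like attractors}, Adv.\ Math.\ {\bf 429} (2023); arXiv:2104.14780.

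\bibitem{BS2} J.\ Boro\'nski, S.\ \v Stimac, \emph{The pruning front conjecture, folding patterns and classification of H\'enon maps in the presence of strange attractors}, arXiv:2302.12568.

\bibitem{BB} K.\ Brucks, H.\ Bruin, \emph{Subcontinua of inverse limit spaces of unimodal maps}, Fund.\ Math.\ {\bf 160} (1999), 219--246.

\bibitem{BM} K.\ Brucks, M.\ Misiurewicz, \emph{The trajectory of the turning point is dense for almost all tent maps}, Ergodic Theory Dynam.\ Systems {\bf 16} (1996), 1173--1183.

\bibitem{BrS1} H.\ Bruin, S.\ \v Stimac, \emph{Entropy of homeomorphisms on unimodal inverse limit spaces}, Nonlinearity {\bf 26} (2013), 991--1000.

\bibitem{BrS2} H.\ Bruin, S.\ \v Stimac, \emph{Fibonacci-like unimodal inverse limit spaces and the core Ingram conjecture}, Topol.\ Methods Nonlinear Anal.\ {\bf 47} (2016), 147--185.

\bibitem{CP} S.\ Crovisier, E.\ Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment.\ Math.\ Helv.\ {\bf 93} (2018), 377--400.

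\bibitem{D} M.\ Demers, \emph{Uniqueness and exponential mixing for the measure of maximal entropy for piecewise hyperbolic maps}, Discrete Contin.\ Dyn.\ Syst.\ {\bf 41} (2021), 217--256.

\bibitem{H} M.\ H\'enon, \emph{A two-dimensional mapping with a strange attractor}, Comm.\ Math.\ Phys.\ {\bf 50} (1976), 69--77.

\bibitem{IS} Y.\ Ishii, D.\ Sands, \emph{Monotonicity of the Lozi family near the tent-maps}, Comm.\ Math.\ Phys.\ {\bf 198} (1998), 397--406.

\bibitem{L} R.\ Lozi, \emph{Un attracteur \'etrange (?) du type attracteur de H\'enon}, J.\ Physique {\bf 39} (Coll.\ C5) (1978), 9--10.

\bibitem{M} M.\ Misiurewicz, \emph{Strange attractors for the Lozi mappings}, Ann.\ New York Acad.\ Sci.\ {\bf 357} (1980), 348--358.

\bibitem{MS} M.\ Misiurewicz, S.\ \v Stimac, \emph{Symbolic dynamics for Lozi maps}, Nonlinearity {\bf 29} (2016), 3031--3046.

\bibitem{MS2} M.\ Misiurewicz, S.\ \v Stimac, \emph{Lozi-like maps}, Discrete Contin.\ Dyn.\ Syst.\ {\bf 38} (2018), 2965--2985.

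\bibitem{WY} Q.\ Wang, L.-S.\ Young, \emph{Strange attractors with one direction of instability}, Comm.\ Math.\ Phys.\ {\bf 218} (2001), 1--97.

\bibitem{W} R.\ F.\ Williams, \emph{One-dimensional non-wandering sets}, Topology {\bf 6} (1967), 473--487.

\end{thebibliography}

\end{document}
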